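\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\def\real{\mathbb{R}}
\def\integer{\mathbb{Z}}
\def\id{\mathrm{id}}
\def\loc{\mathrm{loc}}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\wid{\mathsf{w}}

\begin{document}
\title[Rigidity and linear response for H\'enon maps]{Smooth rigidity and linear response for deformations of Benedicks--Carleson H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a H\'enon map with Benedicks--Carleson parameters. We show that a homeomorphism close to the identity which conjugates $f$, on a trapping region of the attractor, to a nearby smooth diffeomorphism is a $C^r$ diffeomorphism of the whole region. Here $r$ is arbitrary if the Jacobian is small enough. Along any smooth deformation of $f$ in its topological class, the conjugacy is jointly $C^r$ in the parameter and the point. Hence the SRB measure satisfies linear response, and the twisted cohomological equation has a smooth solution. The proof combines a Furstenberg-type theorem for the tangencies of two horseshoes with a regularity argument which goes through the folds of the attractor.
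\end{abstract}
\maketitle

\section{Introduction}

When a chaotic map $f_t$ depends on a parameter, so does its SRB measure $\mu_t$. Linear response is the assertion that $t\mapsto\int A\,d\mu_t$ is differentiable for smooth observables $A$. Ruelle \cite{Ru1} proved it for uniformly hyperbolic attractors, which are structurally stable. For maps with critical points, it matters whether the family leaves the topological class of $f_0$. Linear response can fail for unimodal families which are transversal to that class \cite{BBS}. It holds for {\it deformations}, that is, families which stay in the class. This was proved by Ruelle \cite{Ru2} for analytic Misiurewicz maps, and by Baladi and Smania \cite{BS} under a generic slow recurrence condition. The tangent vector $v$ of a deformation satisfies one linear condition, called horizontality, under which the twisted cohomological equation
\begin{equation}\label{tce}
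v=\alpha\circ f-Df\cdot\alpha
\end{equation}
has a continuous solution $\alpha$ \cite{BS}. In general neither $\alpha$ nor the conjugacies are smooth.

Baladi and Smania \cite{BS} asked what becomes of this theory for H\'enon-like maps, and observed that no notion of horizontality was available there (see also \cite{Ba}). The attractors of Benedicks and Carleson \cite{BC} carry a unique SRB measure \cite{BY1}, which varies continuously on the set of good parameters \cite{ACF}. But the critical point is replaced by a Cantor set of tangencies, and it is not even clear that a map topologically conjugate to such an attractor inherits its nonuniform hyperbolicity.

We answer the question for deformations of these attractors, and the answer is quite different from the one-dimensional one. Our main result, Theorem~\ref{rigid}, says that {\it topological conjugacy implies smooth conjugacy} near a Benedicks--Carleson map. The second map is an arbitrary nearby diffeomorphism. Nothing is assumed on its periodic orbits or on its hyperbolicity, and the conjugacy is smooth on an open set containing the attractor. Theorem~\ref{linresp} deduces linear response along every deformation, and shows that horizontality means smooth solvability of \eqref{tce}.

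Let us compare with earlier work. Palis \cite{Pa} discovered that a tangency between the invariant manifolds of two saddles makes a ratio of Lyapunov exponents a topological invariant. For a homoclinic tangency with an irrational ratio, conjugacies are rigid along the invariant manifolds of the saddle (Posthumus \cite{Po}). These results concern maps with an exact tangency between periodic orbits. Maps with infinitely many such moduli are dense in Newhouse domains \cite{GST}, see also \cite{HMT}, and Benedicks--Carleson maps are limits of maps with homoclinic tangencies \cite{Ur}. Boro\'nski and \v Stimac \cite{BoS} classify H\'enon attractors topologically by their kneading data. For Anosov maps of surfaces, a conjugacy is smooth {\it provided} that it preserves periodic multipliers \cite{dlL}. The proof uses Journ\'e's lemma \cite{Jo}, which needs two transverse foliations and is not available here.

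\smallskip
The proof has three parts. First, we find in the attractor two horseshoes with a large Cantor set of tangencies. This uses the bound periods of \cite{BC} and a selection argument in the spirit of Newhouse's gap lemma \cite{Ne}.

Second, we zoom in on these tangencies. The limits are affine maps from a stable manifold to an unstable manifold, like the relative configurations of Moreira and Yoccoz \cite{MY}. We prove that the limits include all translates of one linear map, which forces any conjugacy to be linear on both manifolds. The last implication elaborates on the idea of \cite{Pa}. The existence of all translates is a nonlinear relative of Furstenberg's theorem \cite{Fu}. We obtain it by adding many small shifts, much as repeated convolution raises entropy in \cite{LMP}. The shifts come from a nonintegrability condition of the kind introduced by Dolgopyat \cite{Do}: one transverse Cantor set is $C^2$ and the other is far from it. No further parameters are excluded.

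Third, we pass from the invariant manifolds to an open set. At each point and scale we approximate the conjugacy by a smooth model. Near the folds the model must be pulled back from a later time, and each derivative seems to cost one inverse Jacobian per step. Since the models stay bounded, Moser's inequality shares a single such factor among all derivatives. Expansion for the second map is proved in the same induction.

\smallskip
We leave the following questions open.

$\bullet$ Is the conjugacy $C^\infty$ for a fixed Jacobian? Can one remove the assumption that it is close to the identity?

$\bullet$ Do the theorems hold when the base map is any rank one attractor of \cite{WY}?

$\bullet$ Is every continuous solution of \eqref{tce} smooth, when $v$ is smooth and $f$ is a Benedicks--Carleson map?

\smallskip
Section~\ref{formal} contains the statements. The translations are constructed in Section~\ref{transl} and used in Section~\ref{linear}. Section~\ref{henon} constructs the horseshoes, and Section~\ref{final} proves the two main theorems. Two technical lemmas are proved in the appendices.

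\section{Formal statement of the results}\label{formal}

\subsection{Benedicks--Carleson maps}
We write the H\'enon map as
$$f(x,y)=(1-ax^2+by,\,x)\,,\qquad \beta=|b|>0\,,\qquad \ell=\log(1/\beta)\,.$$
Throughout, $a<2$ is close to $2$ and $\beta\ll2-a$. The square $U=(-1-2\beta,1+2\beta)^2$ contains $f(U)$ and the closure of $f^2(U)$, and $\|Df\|\le5$ on $U$. The attractor is $\Omega=\bigcap_{n\ge0}f^n(U)$.

Let $p$ be the saddle fixed point near $(1/2,1/2)$. Its local stable manifold is $W^s_\loc(p)=\{\pi=0\}$, where $\pi(x,y)=x-X_p(y)$, $|y|\le2$, and $X_p'=O(\beta)$. Its unstable manifold contains a graph through $p$,
$$\Gamma(s)=(s,Y_p(s))\,,\qquad |s|\le 0.9\,.$$

\begin{definition}\label{defBC}
Let $\chi,\gamma\in(0,1)$ and let $K,K'\ge1$ be integers. We say that $f$ is {\it $(\chi,\gamma,K,K')$-Benedicks--Carleson} if the following two properties hold.

(BC1) {\it Critical orbits.} For $1\le j\le1/\gamma$, each component of $f^j(U)\cap\{|x|<1/2\}$ contains a graph over $(-1/2,1/2)$, of $C^2$ norm at most $K$, with a point $\zeta$ such that for all $n\ge1$
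$$\|Df^n(f\zeta)\|\ge K^{-1}e^{\chi n}\,,\qquad |c_n|\ge K^{-1}e^{-\gamma n}-\beta^{1/2}\,,\qquad |Df^n(\zeta)\mathbf t|\le K\,.$$
Here $c_n$ is the abscissa of $f^n(\zeta)$, and $\mathbf t$ is the unit tangent to the graph at $\zeta$.

(BC2) {\it Escape.} Each subinterval of $[-0.9,0.9]$ of length $\rho\le1/2$ contains a point $s$ such that, for some $n\le K'\log(1/\rho)$,
$$f^n(\Gamma(s))\in W^s_\loc(p)\,,\qquad |(\pi\circ f^n\circ\Gamma)'(s)|\ge1\,.$$
\end{definition}

These are standard outputs of the construction of \cite{BC}; see \cite{MV,BY1,BY2}, and also \cite[Theorem 1.1]{WY} for (BC1). Property (BC1) expresses exponential growth, slow recurrence and tangency for the critical points of bounded generation. Property (BC2) is the escape estimate on $W^u(p)$: an arc of length $\rho$ has a subarc which is expanded, in $O(\log(1/\rho))$ steps, onto a free curve of definite length, and a bounded number of further steps makes this curve cross $W^s_\loc(p)$.

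In that construction one fixes $\chi$, then $\gamma$ as small as desired, then an interval $[a_0,a_1]$ with $a_1<2$ as close to $2$ as desired, and finally any small $b>0$. The constant $K$ is fixed before the interval, $K'$ is fixed before $b$, and the resulting set of values of $a$ has positive Lebesgue measure. Our constants are chosen in the same order. Apart from the existence and uniqueness of the SRB measure \cite{BY1}, (BC1) and (BC2) are all that we use about these parameters.

\subsection{Smooth rigidity}
We endow the $C^\infty$ diffeomorphisms of the plane with the compact-open $C^\infty$ topology. A {\it conjugacy} from $f$ to $g$ is a continuous injective map $h:U\to\real^2$ such that $h\circ f=g\circ h$.

\begin{theorem}[Smooth rigidity]\label{rigid}
For each $\chi$ there is $\gamma_0>0$ such that, for all $\gamma\le\gamma_0$ and $K$, there is $a_0<2$ with the following property. For all $a_1\in(a_0,2)$, $K'$ and $r\ge2$, there is $b_0>0$ such that the following holds for every $(\chi,\gamma,K,K')$-Benedicks--Carleson map $f$ with $a\in[a_0,a_1]$ and $0<|b|<b_0$.

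If $g$ is a $C^\infty$ diffeomorphism close enough to $f$, then every conjugacy $h$ from $f$ to $g$ with $\sup|h-\id|$ small enough is a $C^r$ diffeomorphism from $U$ onto $h(U)$.
\end{theorem}

\subsection{Linear response and horizontality}
A {\it deformation} of $f$ is a $C^\infty$ family of diffeomorphisms $f_t$, with $f_0=f$, for which there are conjugacies $h_t$ from $f$ to $f_t$ with $h_0=\id$ and $h_t\to\id$ uniformly as $t\to0$.

\begin{theorem}[Linear response]\label{linresp}
Let $f$ be as in Theorem~\ref{rigid}, with a unique SRB measure $\mu$ in $U$, and let $f_t$ be a deformation of $f$. Then $(t,z)\mapsto h_t(z)$ is $C^r$ for small $|t|$ and $z\in U$. The $C^{r-1}$ vector field $\alpha=\partial_th_t|_{t=0}$ solves \eqref{tce} on $U$ for $v=\partial_tf_t|_{t=0}$. The unique SRB measure of $f_t$ in $h_t(U)$ is $\mu_t=(h_t)_*\mu$. For $1\le j\le r$ and $A\in C^j$, the function $t\mapsto\int A\,d\mu_t$ is $C^j$, and
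\begin{equation}\label{formula}
\partial_t\int A\,d\mu_t\Big|_{t=0}=\int dA(\alpha)\,d\mu\,.
\end{equation}
\end{theorem}

\begin{remark}
Conversely, conjugating $f$ by the flow of a compactly supported smooth field $\alpha$ gives a deformation whose tangent vector is given by \eqref{tce}. Every periodic multiplier in $\Omega$ is constant along a deformation, for small $t$. Formula \eqref{formula} is a resummation of Ruelle's series, because \eqref{tce} gives
$$\sum_{n<N}\int d(A\circ f^n)_{f(z)}(v(z))\,d\mu(z)=\int dA(\alpha)\,d\mu-\int d(A\circ f^N)(\alpha)\,d\mu\,.$$
\end{remark}

\subsection{Thick tangencies}
In this subsection, and in Sections~\ref{transl} and~\ref{linear}, $f$ may be any area-contracting $C^\infty$ diffeomorphism of the plane. A {\it horseshoe} is an infinite, transitive, locally maximal, totally disconnected hyperbolic set.

Let $\Lambda_1$ be a two-leg horseshoe, in a rectangle, for an iterate $F=f^{k_0}$. Identify it with $\{0,1\}^\integer$, so that the past $\omega_{-1}\omega_{-2}\dots$ labels the local unstable leaf of $\omega$. Let $[\omega,\omega']$ have the past of $\omega$ and the future of $\omega'$. With $\varphi=\log\|DF|E^s\|$, put
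$$\Delta(\omega,\omega')=\sum_{n\in\integer}\bigl(\varphi(F^n\omega)-\varphi(F^n[\omega,\omega'])-\varphi(F^n[\omega',\omega])+\varphi(F^n\omega')\bigr)\,.$$
This sum does not change if a constant or a H\"older coboundary is added to $\varphi$.

\begin{definition}
The horseshoe $\Lambda_1$ is {\it nonlinear} if there are $C$ and $0<\lambda_1\le\lambda_2<1<\sigma_1\le\sigma_2$ such that, on $\Lambda_1$ and for all $n\ge0$,
$$C^{-1}\lambda_1^n\le\|DF^n|E^s\|\le C\lambda_2^n\,,\qquad C^{-1}\sigma_1^n\le\|DF^n|E^u\|\le C\sigma_2^n\,,$$
\begin{gather}
\label{pinch}\sigma_2\le\sigma_1^{3/2}\,,\qquad\lambda_1\ge\lambda_2^{3/2}\,,\qquad\lambda_2\le\sigma_2^{-2}\,,\\
\label{NL}|\Delta(\omega,\omega')|\ge C^{-1}\sigma_2^{-n}\quad\text{whenever }\omega_{-1}\ne\omega'_{-1}\text{ and }\omega_n\ne\omega'_n\,.
\end{gather}
\end{definition}

Fix $M=200$. A {\it thick tree} is a rooted tree of finite binary words in which each vertex $w$ has at least $2^{M-1}$ children, all of the form $ww'$ with $|w'|=M$. We read its branches $\theta=\theta_1\theta_2\dots$ as pasts in $\Lambda_1$.

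\begin{definition}
A nonlinear horseshoe $\Lambda_1$ and a horseshoe $\Lambda_2$ have a {\it thick tangency} if there are a thick tree and a continuous map $\theta\mapsto\xi(\theta)$ on its branches with the following property. The unstable leaf $\theta$ of $\Lambda_1$ has a quadratic tangency at $\xi(\theta)$ with a stable leaf of $\Lambda_2$. Here the local leaves may be prolonged, by a length independent of $\theta$.
\end{definition}

We call a conjugacy {\it linear} on an invariant manifold of a saddle if it is linear in the smooth coordinates which linearise the two maps on the corresponding manifolds.

\begin{theorem}[Linearity on invariant manifolds]\label{thmlin}
Assume that $\Lambda_1$ and $\Lambda_2$ have a thick tangency. Let $h$ be a topological conjugacy from $f$ to a $C^\infty$ diffeomorphism $g$, defined on a neighbourhood of the orbits of $\Lambda_1$, $\Lambda_2$ and the points $\xi(\theta)$. Assume that $h(\Lambda_1)$ and $h(\Lambda_2)$ are hyperbolic. Let $p_1\in\Lambda_1$ be the point with all symbols $0$, and let $p_2\in\Lambda_2$ be periodic. Then $h$ is linear on $W^s_\loc(p_1)$ and on $W^u_\loc(p_2)$.
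\end{theorem}

\begin{proposition}\label{thick}
A map $f$ as in Theorem~\ref{rigid} has horseshoes $\Lambda_1,\Lambda_2\subset\Omega$ with a thick tangency. Moreover, $W^s(\Lambda_1)$ meets $W^u(p)$ transversally, and $W^u(\Lambda_2)$ meets $W^s(p)$ transversally.
\end{proposition}

\section{Thick tangencies produce all translations}\label{transl}

\subsection{Charts}
We use the following standard facts (\cite[Chapter 4 and Appendix 1]{PT} and the section theorem of \cite{HPS}). The invariant laminations of a horseshoe extend to locally invariant foliations of a neighbourhood, with $C^{1+\kappa}$ tangent fields for some $\kappa>0$. The stable foliation of $\Lambda_2$ can be taken $C^2$, since $f$ contracts area. For the unstable foliation of $\Lambda_1$, any $\kappa$ with $\lambda_1^{-\kappa}<\sigma_1$ is allowed. By \eqref{pinch} we may thus assume
\begin{equation}\label{holder}
\lambda_2^\kappa\le\sigma_2^{-2/5}\,.
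\end{equation}

Replace the tree by the subtree above a long vertex, and iterate the foliations finitely many times. Then both foliations are defined on a small open set $O$ containing all $\xi(\theta)$, and they are tangent along a $C^1$ curve transverse to both. Let $v:O\to\real$ be a $C^2$ submersion constant on stable leaves. Let $u$ be the $C^1$ submersion constant on unstable leaves and equal to $v$ on the curve of tangencies. We choose the sign so that $v\ge u$. Let $E$ be the Cantor set of values $u(\xi(\theta))$.

Identify $W^s(p_1)$ and $W^u(p_2)$ with $\real$ so that the return maps are $y\mapsto\lambda y$ and $x\mapsto\sigma x$. The set $\cK=\Lambda_1\cap W^s_\loc(p_1)$ is the attractor of two $C^{1+\kappa}$ maps $S_0(y)=\lambda y$ and $S_1$ of an open interval $I\supset\cK$. For a word $w$ extending the root, the {\it $u$-chart} $S_w:I\to\real$ is $S_{w_1}\circ\dots\circ S_{w_n}$ followed by the holonomy to the coordinate $u$.

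Similarly, a Markov partition of $\Lambda_2$ gives finitely many Cantor sets $\cL_i$ in open unstable arcs $I_i$. An {\it $s$-chart} $T:I_i\to\real$ follows an admissible word backwards and then slides along stable leaves to the coordinate $v$. One of the arcs $I_i$ is a neighbourhood of $0$ in $W^u(p_2)$, and its charts are called {\it centred}. Bounded distortion gives the following properties, with uniform constants.

\begin{enumerate}
\item[(C1)] The functions $\log|S_w'|$ are equicontinuous, and $T''/T'$ is bounded.
\item[(C2)] For $z\in E$ and small $\rho$, there is an $s$-chart with $z\in T(\cL_i)$ and $|T'|\asymp\rho$. The ball $B(z,\rho)$ contains the images of a $u$-chart and of a centred $s$-chart with derivatives $\asymp\rho$. It also contains a point of $E$ at distance $\asymp\rho$ from $z$.
\item[(C3)] If the image of a $u$-chart lies in a ball centred on $S_w(\cK)$, of radius a small enough multiple of $|S_w'|$, then its word extends $w$. The same holds for $s$-charts.
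\end{enumerate}

\subsection{Different words give different configurations}
We say that four words, or four points $y^1,\dots,y^4$ of $\cK$, form a {\it $j$-quadruple} if the longest common prefix of $y^1,y^3$ has length in $[2j,2j+M)$, while those of $y^1,y^2$ and of $y^3,y^4$ have lengths in $[10j,10j+M)$.

\begin{lemma}\label{separ}
Given $C$, let $j$ be large, and let $w$ be a word which is long enough in terms of $j$. Let $(y^i)$ be a $j$-quadruple in $\cK$, and let $\omega\ne\tilde\omega$ be words of length $j$. Let $T,\widetilde T$ be $s$-charts such that $\phi=T^{-1}\circ S_{w\omega}$ and $\tilde\phi=\widetilde T^{-1}\circ S_{w\tilde\omega}$ are defined on the convex hull of the $y^i$, with derivatives of modulus in $[1/C,C]$. Then
$$\max_i|\phi(y^i)-\tilde\phi(y^i)|\ge\lambda_2^{17j}\,.$$
\end{lemma}

\begin{proof}
Put $X(\phi)=\log|\phi(y^1)-\phi(y^2)|-\log|\phi(y^3)-\phi(y^4)|$. The points $\phi(y^i)$ lie within $O(\lambda_2^{2j})$ of each other. So (C1) and \eqref{pinch} give $X(\phi)=X(S_{w\omega})+O(\sigma_2^{-4j})$. By \eqref{holder},
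$$X(S_{w\omega})=X(\id)+\log\bigl|S'_{w\omega}(y^1)/S'_{w\omega}(y^3)\bigr|+O(\sigma_2^{-4j})+o(1)\,.$$
The term $o(1)$ accounts for the final holonomy and tends to zero as $|w|\to\infty$.

Subtract the same expression for $\tilde\omega$. The cocycle $\log|S_i'|$ depends only on the past and is cohomologous to $\varphi$. Hence the difference of the two logarithms is $\pm\Delta+o(1)$, where $\Delta$ is evaluated at two sequences with pasts $y^1,y^3$, whose futures begin with the reversals of $w\omega$ and $w\tilde\omega$. As long as the last symbols of the pasts agree, $\Delta$ is unchanged when $F^{-1}$ is applied to both sequences. So \eqref{NL} gives $|\Delta|\ge c\,\sigma_2^{-3j}$, and therefore $|X(\phi)-X(\tilde\phi)|\ge c\,\sigma_2^{-3j}/2$.

If the conclusion failed, this difference would be $O(\lambda_2^{17j}\lambda_1^{-10j})$, which is $O(\sigma_2^{-4j})$ by \eqref{pinch}.
\end{proof}

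\subsection{Shifts}
An {\it $\eta$-shift of size $d\ne0$} at $z\in E$ is a pair $(G,H)$ of maps on $B(z,|d|/\eta)$, with derivatives in $[1-\eta,1+\eta]$, such that $G(z)-H(z)=d$. We also require that $G\circ S$ is a $u$-chart for every $u$-chart $S$ with image in this ball, and that $H$ has the same property for $s$-charts.

\begin{lemma}[Shifts at a positive proportion of scales]\label{shifts}
There is $\vartheta>0$ such that for all $\eta>0$, $n\ge n(\eta)$, $m\ge m(\eta,n)$ and $z_0\in E$, there is $z\in E\cap B(z_0,2^{-m})$ with the following property. For at least $\vartheta n$ integers $i\in[m,m+n)$, there is an $\eta$-shift $(G,H)$ at $z$ with $2^{-i-1}<|d|\le2^{-i}$ and $|G(z)-z_0|\le2^{-m}$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small. Let $w$ be the shortest vertex on the branch of $z_0$ with $S_w(I)\subset B(z_0,2^{-m})$. Let $j$ be a large multiple of $M$. We shall find $j/100$ integers $i$ as required in $[m,m+C_1j)$, with $C_1$ independent of $\eta$. Taking $j$ maximal with $C_1j\le n$ then proves the lemma.

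There are at least $2^{j-j/M}$ words $\omega$ of length $j$ such that $w\omega$ is a vertex. Fix one, and choose uniformly at random a $j$-quadruple $(Y^i)$ of words of length $20j$. This amounts to choosing at most $80j/M=2j/5$ blocks of length $M$. Each block stays in the tree with conditional probability at least $1/2$, or at least $1/4$ for the three blocks which must differ from a sibling. So all four $w\omega Y^i$ are vertices with probability at least $2^{-2j/5-3}$. Hence one quadruple works for at least $2^{j/2}$ words $\omega$. Choose $y^i\in\cK$ with address beginning with $Y^i$, and $z^i_\omega\in E$ with address beginning with $w\omega Y^i$.

By (C2), choose an $s$-chart $T_\omega$ whose Cantor set contains $z^1_\omega$, with $|T_\omega'|\asymp|S_{w\omega}'|$, and put $\phi_\omega=T_\omega^{-1}\circ S_{w\omega}$. Let $\eta'>0$. Sort the words $\omega$ by the domain of $T_\omega$ and by the point $x_\omega=T_\omega^{-1}(z^1_\omega)$ up to an error $\eta'$. Sort them further by the signed numbers $S'_{w\omega}(y^1)$ and $T'_\omega(x_\omega)$ up to a factor $1+\eta'$. There are $O_{\eta'}(j)$ classes, so one class has at least $2^{j/3}$ elements.

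By Lemma~\ref{separ}, the vectors $(\phi_\omega(y^i))_i\in\real^4$ are $\lambda_2^{17j}$-separated. So, for one of the four points, which we call $y$, at least $2^{j/12-1}$ of the numbers $\phi_\omega(y)$ are $\lambda_2^{17j}$-separated. Divide their convex hull into four equal parts, keep the numbers in the most populated part, and repeat until a single number $\phi_{\omega_0}(y)$ is left. At each stage, one endpoint of the hull is at distance at least half its length from $\phi_{\omega_0}(y)$. This gives at least $j/24-1$ words $\omega_l$ such that $t_l=\phi_{\omega_l}(y)-\phi_{\omega_0}(y)$ satisfies
$$|t_l|\ge\lambda_2^{17j}\,,\qquad|t_{l+1}|\le|t_l|/2\,.$$
Let $z$ be the point $z^i_{\omega_0}$ which corresponds to $y$, and put
$$G_l=S_{w\omega_l}\circ S_{w\omega_0}^{-1}\,,\qquad H_l=T_{\omega_l}\circ T_{\omega_0}^{-1}\,.$$
Since $|S_{w\omega_0}^{-1}(z)-y|=O(\lambda_2^{20j})$, the number $d_l=G_l(z)-H_l(z)$ equals $t_lT'_{\omega_0}(x_{\omega_0})$ up to a factor close to $1$. Also $|t_l|\le2\eta'$ for large $j$. If $\eta'$ is small in terms of $\eta$, then (C1) and (C3) show that $(G_l,H_l)$ is an $\eta$-shift. We have $G_l(z)\in S_w(I)$ and $c\,\lambda_1^j\lambda_2^{17j}2^{-m}\le|d_l|\le2^{-m}$. Finally, each interval $(2^{-i-1},2^{-i}]$ contains at most two of the $|d_l|$.
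\end{proof}

\subsection{Adding shifts}
Fix $z_*=u(\xi_*)\in E$, where $\xi_*$ is one of the tangencies. A sequence $(T_j)$ of centred $s$-charts is {\it admissible} if the images shrink to $z_*$ and $T_j(x)=\widehat T_j(\sigma^{-N_j}x)$, with $\widehat T_j$ centred and $N_j\to\infty$. Admissible sequences of $u$-charts are defined in the same way, with $\lambda^{N_j}$. These formulas extend the charts to intervals which exhaust $\real$, and by (C1)
\begin{equation}\label{affine}
(T_j(x)-T_j(0))/T_j'(0)\to x\quad\text{locally uniformly,}
\end{equation}
and likewise for $u$-charts.

\begin{proposition}[All translations occur]\label{alltr}
There is $s_*\ne0$ such that, for every $t\in\real$, there are admissible sequences $(S_j)$ and $(T_j)$ with $T_j^{-1}(S_j(y))\to s_*y+t$ for all $y$.
\end{proposition}

\begin{proof}
Let $q$ be a large integer. Put $n_{q+1}=1$. For $l=q,\dots,1$, put $\eta_l=q^{-3}2^{-n_{l+1}}$, and let $n_l\ge n(\eta_l)$ be a multiple of $n_{l+1}$. Let $m_1\ge q$ exceed all $m(\eta_l,n_l)$, and put $z_0=z_*$.

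Given $z_{l-1}$ and the window $W_l=[m_l,m_l+n_l)$, Lemma~\ref{shifts} gives a point $z_l$ and a set $P_l\subset W_l$ of scales of $\eta_l$-shifts. Cut $W_l$ into windows of length $n_{l+1}$, and let $W_{l+1}$ be one which maximises $\sum_{l'\le l}\#(P_{l'}\cap W_{l+1})$. By induction,
$$\sum_{l'\le l}\#(P_{l'}\cap W_l)\ge l\vartheta n_l\,.$$
So some $i\in W_q$ belongs to at least $\vartheta q$ of the sets $P_l$. Put $\delta=2^{-i}$. We keep at least $\vartheta q/2$ levels $l_1<l_2<\cdots$ whose shifts $(G_l,H_l)$ at scale $i$ have sizes of the same sign, say $d_l\in(\delta/2,\delta]$.

On $B(z_q,q\delta)$, consider
$$G^{(e)}=G_{l_1}\circ\dots\circ G_{l_e}\,,\qquad H^{(e)}=H_{l_1}\circ\dots\circ H_{l_e}\,.$$
For $l'>l$ we have $2^{-m_{l'}}\le2^{n_{l+1}}\delta$. Moreover $|z_{l'}-z_{l'-1}|\le2^{-m_{l'}}$, and the maps of level $l'$ move points by at most $4\cdot2^{-m_{l'}}$. So the maps of level $l$ are applied only within $10q2^{n_{l+1}}\delta$ of $z_l$. There they are defined, and they differ from translations by at most $10\delta/q^2$. Hence $G^{(e)}$ and $H^{(e)}$ have derivatives $1+O(q^{-2})$, and
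$$G^{(e)}(y)-H^{(e)}(y')=y-y'+d_{l_1}+\dots+d_{l_e}+O(\delta)\,.$$
With $\rho=\vartheta q\delta/10$, these partial sums are $\delta$-dense in $[0,2\rho]$.

By (C2), the ball $B(z_q,\rho)$ contains two points of $E$ at distance $\asymp\rho$. Choose a $u$-chart $S$ near the left one and a centred $s$-chart $T$ near the right one, with derivatives $\asymp\rho$, so that $T(0)-S(0)\in[c\rho,3\rho/2]$. As $e$ varies, the charts $\widehat S=G^{(e)}\circ S$ and $\widehat T=H^{(e)}\circ T$ have the derivatives of $S$ and $T$, up to a factor $1+O(q^{-2})$. The numbers $(\widehat S(0)-\widehat T(0))/\widehat T'(0)$ are $O(1/q)$-dense in a fixed neighbourhood of $0$.

Precompose these charts with $\lambda^{N}$ and $\sigma^{-N'}$, where $N,N'\to\infty$ with $q$, $|\lambda^N\sigma^{N'}|\asymp1$, and $|\sigma|^{N'}=o(q)$. Along a subsequence of values of $q$, the ratio $\lambda^N\sigma^{N'}S'(0)/T'(0)$ tends to some $s_*\ne0$. For each $t$, a suitable choice of $e=e(q)$ gives the required limit, by \eqref{affine}.
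\end{proof}

\section{Proof of Theorem~\ref{thmlin}: Linearity on invariant manifolds}\label{linear}

\subsection{A topological description of the limits}
Let $(T_j)$ be admissible, and let $n_j$ be the number of iterates of $f$ undone by $T_j$. Choose $b_j\to\xi_*$ with $v(b_j)=T_j(0)$. Then $f^{n_j}(b_j)\to p_2$.

\begin{lemma}\label{top}
For $\xi_j\to\xi_*$ and $x\in W^u(p_2)=\real$, the following are equivalent.
\begin{enumerate}
\item[(i)] $(v(\xi_j)-T_j(0))/T_j'(0)\to x$.
\item[(ii)] For every $\delta>0$ and every large enough multiple $N$ of the period of $p_2$, we have $f^{n_j-N}(\xi_j)\to f^{-N}(x)$, and for large $j$ the orbits of $\xi_j$ and $b_j$ stay $\delta$-close up to time $n_j-N$.
\end{enumerate}
\end{lemma}

\begin{proof}
As long as the two orbits are close, let $t_i$ be the transverse coordinate of the stable leaf of $f^i(\xi_j)$, measured from the leaf of $f^i(b_j)$. The $t_i$ are obtained from $v(\xi_j)$ by the uniformly expanding maps whose composition is $T_j^{-1}$. Since stable leaves are contracted, the distance between the orbits is $O(|t_i|)+o(1)$ as $j\to\infty$. So (ii) holds if and only if $T_j^{-1}(v(\xi_j))$ is defined and tends to $x$. By \eqref{affine}, this is (i).
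\end{proof}

There is a symmetric statement for $u$-charts and backward orbits. Given admissible $(S_j)$ and $(T_j)$, let $D$ be the set of $(y,x)\in\real^2$ for which some sequence $\xi_j\to\xi_*$ satisfies both (i) and
$$(u(\xi_j)-S_j(0))/S_j'(0)\to y\,.$$

The sets $h(\Lambda_i)$ are horseshoes, so they have their own foliations, with $C^1$ first integrals $\tilde u,\tilde v$ near $h(\xi_*)$. The orbit segments of $h(b_j)$ define admissible charts $\widetilde T_j$ for $g$, and we define $\widetilde S_j$ in the same way. Let $\widetilde D$ be the resulting set. Let $h^s$ and $h^u$ be the restrictions of $h$ to $W^s_\loc(p_1)$ and $W^u_\loc(p_2)$ in linearising coordinates, extended equivariantly to homeomorphisms of $\real$. Lemma~\ref{top} applies to $g$ as well, and condition (ii) is invariant under $h$. Therefore
\begin{equation}\label{DD}
\widetilde D=(h^s\times h^u)(D)\,.
\end{equation}

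\begin{lemma}\label{half}
After passing to a subsequence, there is a nonzero affine function $L$ on $\real^2$ with $\{L>0\}\subset\widetilde D\subset\{L\ge0\}$. The same holds for $D$.
\end{lemma}

\begin{proof}
The two leaves through $h(\xi_*)$ are the images under $h$ of the two leaves through $\xi_*$. Locally they meet only at this point, without crossing, so they are tangent. We normalise $\tilde u$ and $\tilde v$ so that they vanish and have the same differential at $h(\xi_*)$, with $\tilde v>0$ elsewhere on the leaf $\tilde u=0$.

In a small closed box, let $\psi(c)$ be the minimum of $\tilde v$ on the leaf $\tilde u=c$. The minimisers tend to $h(\xi_*)$ as $c\to0$, so $\psi(c)-\psi(c')=(1+o(1))(c-c')$ as $c,c'\to0$. Near the origin, the image of the box under $(\tilde u,\tilde v)$ is $\{\tilde v\ge\psi(\tilde u)\}$. A sequence in the box tends to $h(\xi_*)$ if and only if its image tends to the origin. For a sequence whose rescaled coordinates tend to $(y,x)$, we have
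$$\tilde v-\psi(\tilde u)=\widetilde T_j'(0)(x+o(1))-\widetilde S_j'(0)(y+o(1))+\widetilde T_j(0)-\psi(\widetilde S_j(0))\,.$$
Normalise the three coefficients to a unit vector, and let $L$ be given by a limit of these vectors. The proof for $D$ is the same, with $\psi=\id$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmlin}]
Fix $t$, put $L_t(y)=s_*y+t$, and take the charts of Proposition~\ref{alltr}. Along any subsequence, the closure of $D$ is a half-plane bounded by the graph of $L_t$. By \eqref{DD}, the closure of $\widetilde D$ is the region on one side of the graph of $h^u\circ L_t\circ(h^s)^{-1}$. By Lemma~\ref{half}, this graph is a line.

It follows that $h^u\circ L_t\circ L_0^{-1}\circ(h^u)^{-1}$ is affine. For $t\ne0$ it has no fixed point, so it is a translation. Thus $h^u(x+t)=h^u(x)+h^u(t)$ for all $x$ and $t$, and $h^u$ is linear. Then $h^s$ is linear too.
\end{proof}

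\subsection{Transfer to other saddles}

\begin{lemma}\label{transfer}
Let $q$ and $h(q)$ be saddle fixed points of $f$ and $g$. Let $Z$ be a smooth curve crossing $W^s(q)$ transversally at $Z(0)$, such that $h\circ Z$ is smooth and $h$ is a conjugacy near the closure of the forward orbit of $Z(0)$. Assume either that $h\circ Z$ is transverse to $W^s(h(q))$ at $0$, or that the unstable multipliers of $q$ and $h(q)$ agree. Then both statements hold, and $h$ is linear on $W^u_\loc(q)$. Moreover, $|(g^n\circ h\circ Z)'(0)|/|(f^n\circ Z)'(0)|$ tends to the modulus of the derivative of $h$ along $W^u(q)$ at $q$.
\end{lemma}

\begin{proof}
Let $\sigma,\tilde\sigma$ be the multipliers. By bounded distortion, the curves $f^n(Z(\sigma^{-n}t))$ and $g^n(h(Z(\tilde\sigma^{-n}t)))$ converge in $C^1$ to the curves $ct$ and $\tilde ct$ in the linearised unstable manifolds. Here $c\ne0$, and $\tilde c\ne0$ exactly when $h\circ Z$ is transverse.

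For small $t\ne0$, the point $g^n(h(Z(\sigma^{-n}t)))$ tends to $h^u(ct)\ne0$, and its orbit stays near $h(q)$ from a fixed time up to time $n$. If $\tilde c\ne0$, this forces $(\tilde\sigma/\sigma)^n$ to have a finite nonzero limit, so $\tilde\sigma=\sigma$. If $\tilde\sigma=\sigma$, then $h^u(ct)=\tilde ct$, which gives all the claims.
\end{proof}

\section{Proof of Proposition~\ref{thick}: Horseshoes in the attractor}\label{henon}

In this section $C$ denotes constants independent of $b$. Only (BC1) is used.

\subsection{Constants, flat arcs and bound periods}
The next lemma is proved in Appendix~\ref{appA}.

\begin{lemma}\label{nonlin}
There is an absolute constant $k_0$ such that, if $a_0$ is close to $2$, $a\in[a_0,a_1]$, and $b$ is small, then $f^{k_0}$ has a nonlinear horseshoe $\Lambda_1$ which lies with $p$ in a horseshoe of $f^2$. Its unstable leaves extend to graphs $y=Y_\theta(x)$ over $[-1/2,1/2]$, with $C^2$ norms at most $C$.

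There are numbers $\mathsf r(w)$, with $\mathsf r(\emptyset)=1$ and $C^{-1}\beta^{k_0}\le\mathsf r(wi)/\mathsf r(w)\le1/2$, such that if $w$ is the longest common prefix of $\theta$ and $\theta'$, then
$$C^{-1}\beta^{k_0}\mathsf r(w)\le\inf|Y_\theta-Y_{\theta'}|\le C\,\mathsf r(w)\,,\qquad\|Y_\theta-Y_{\theta'}\|_{C^1}\le C\inf|Y_\theta-Y_{\theta'}|\,.$$
\end{lemma}

Put
$$\varrho=\beta^{2k_0M}\,,\qquad L=18k_0M\,,\qquad\epsilon=\varrho^9=\beta^L\,,\qquad N=\lceil4L\ell/\chi\rceil\,.$$
Since $N=O(\ell)$, we can fix $k\ge2L$, depending only on $\chi$, such that
\begin{equation}\label{choosek}
\|f^{n}\|_{C^3(U)}\,\beta^{k/2-1}\le\epsilon^{10}\qquad\text{for }n\le N+1\,.
\end{equation}
Set $\gamma_0=\min(1/k,\chi/(500L))$. We next choose $\delta>0$ small in terms of $\chi$, $k$ and $K$. Then we choose $a_0$ close to $2$, then $a_1$, and then $b_0$.

For $1-2x^2$, all $2^k$ inverse branches of order $k$ are holomorphic near the disc $|x|\le1/2$, and their real orbits avoid $0$ and $\pm1$. We solve $x_{i+1}=1-ax_i^2+bx_{i-1}$ near these branches, with $x_0$ and $x_{-k-1}$ given. This shows that $f^k(U)\cap\{|x|<1/2\}$ consists of $2^k$ strips $\Sigma$, of height $O(\beta^k)$. Each contains an arc $Z_\Sigma$ of $f^k(\{y=0\})$, which is the graph of a bounded holomorphic function on the disc.

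Let $\zeta_\Sigma\in Z_\Sigma$ have the same abscissa $c_0(\Sigma)$ as the point given by (BC1). The two graphs are $O(\beta^{k/2})$-close in $C^1$. So \eqref{choosek} shows that $\zeta_\Sigma$ satisfies the inequalities of (BC1) for $n\le N$, with $2K$ in place of $K$. We shall see in Appendix~\ref{appB} that $c_0(\Sigma)=O(\beta^{9/10})$. Put $d(z)=|x-c_0(\Sigma)|$ for $z=(x,y)\in\Sigma$, and $d(z)=1/2$ if $|x|\ge1/2$. The {\it hole} is the set $\{d<\epsilon\}$.

A graph $y=Y(x)$ in $U$ is {\it flat} if $|Y'|,|Y''|\le\beta^{-1/2}$. Its image is the graph of the inverse of $1-ax^2+bY(x)$, so the image is flat wherever $|x|\ge\beta^{1/50}$. An arc is {\it settled} if it and its first $k$ preimages are flat. The $2$-jet of a settled arc in $\Sigma$ is $O(\beta^{k-1})$-close to that of $Z_\Sigma$.

Let $-R_a$ be the negative fixed point of $1-ax^2$. In the metric $(R_a^2-x^2)^{-1/2}|dx|$, this polynomial expands by the factor $2(1+(R_a-1)/(ax^2))^{-1/2}$. Since $R_a-1\ll\delta^2$, the map $f$ expands flat arcs in $\{|x|\ge\delta/2\}$ by at least $1.9$ in this metric. On $U$, the metric is equivalent to $|dx|$ uniformly in $b$. In the central region we use the following form of the bound period estimate of \cite{BC}, proved in Appendix~\ref{appB}.

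\begin{lemma}\label{bound}
Let $z$ lie on a settled arc $J$, with $\epsilon/2\le d(z)\le4\delta$. Let $J'$ be the part of $J$ at horizontal distance at most $d(z)/4$ from $z$. There is $\nu\le N$ such that $f^i(J')\subset\{|x|\ge\beta^{1/50}\}$ for $1\le i\le\nu$, the arc $f^\nu(J')$ is settled, and the map $\psi$ induced by $f^\nu$ on abscissas satisfies
$$|\psi'|\ge d(z)^{-3/4}\,,\qquad|\psi''/\psi'|\le C/d(z)\,.$$
\end{lemma}

Let $z$ be either a point of $U$ close to $(1,0)$, or a point of $\Omega$ with $f^i(z)\in\{|x|\ge\delta\}$ for $0\le i\le k$. Define {\it step times} $0=n_0<n_1<\cdots$ by advancing one iterate when $|x|\ge\delta$, and $\nu$ iterates otherwise. This is possible up to the first visit to the hole, which is a step time. Put $D_i=\|Df^{n_i}(z)\|$ and $d_i=d(f^{n_i}z)$.

\begin{lemma}\label{dist}
Assume that the orbit of $z$ avoids the hole before time $n_m$. Then
\begin{equation}\label{exp}
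D_m\ge C^{-1}\,1.9^{m-i}\,d_i^{-3/4}D_i\qquad\text{for }i<m\,.
\end{equation}
Let $J$ be a segment through $z$ of bounded slope and of length at most $\epsilon^{1/2}/D_m$. For $i\le m$, the arc $f^{n_i}(J)$ is flat, and settled if $n_i\ge k$, and the induced map on abscissas has derivative $\asymp D_i$. For $i<m$, its horizontal length is at most $C\epsilon^{1/4}d_i$. Between step times, the images of $J$ avoid the hole.
\end{lemma}

\begin{proof}
The expansion of each step gives \eqref{exp} for the derivative along any flat direction. The first component of $Df^{n_i}(z)(1,s)$ is affine in $s$ and does not vanish for $|s|\le\beta^{-1/2}$. So it is the same, up to a factor $2$, for all bounded slopes $s$. It is comparable to $D_i$ when the image slope is bounded, which is the case after a step of one iterate. At the end of a bound period we let $D_i$ denote this horizontal derivative instead of the norm; the hole is never entered at such a time.

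Suppose that the distortion on $J$ is at most $2$ up to step $i$. By \eqref{exp}, the horizontal length of $f^{n_i}(J)$, divided by $d_i$, is at most
$$C\epsilon^{1/2}d_i^{-1/4}1.9^{i-m}\le C\epsilon^{1/4}1.9^{i-m}\,.$$
So the next step applies to the whole arc. Each step has nonlinearity at most $C/d_i$, so the total logarithmic distortion is $O(\epsilon^{1/4})$. This closes the induction.
\end{proof}

\subsection{The set of orbits avoiding the hole}

\begin{lemma}\label{hyp}
The set $\Omega_\epsilon$ of points of $\Omega$ whose full orbit avoids the hole is hyperbolic and totally disconnected. The unstable manifold of each of its points crosses $W^s(p)$ transversally. The same holds for $\Omega_{\epsilon/2}$.
\end{lemma}

\begin{proof}
After a visit to $\{|x|<\delta\}$, the next $k+1$ iterates lie outside this set. So Lemma~\ref{dist} applies to any orbit in $\Omega_\epsilon$ after a bounded time, and $\|Df^n\|$ grows exponentially, uniformly on $\Omega_\epsilon$. As the Jacobian is constant and of modulus less than $1$, this implies hyperbolicity. Pushing segments forward from the remote past, we see that each orbit has points whose unstable manifolds contain settled arcs of horizontal length at least $\epsilon^{1/2}/C$.

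Let $J$ be such an arc. If $J$ avoids $\{|x|<\delta\}$, replace it by $f(J)$. If it meets this set and has horizontal length $|J|\le2\delta$, apply Lemma~\ref{bound} at an endpoint with $d\ge|J|/2$, to a subarc of length $|J|/8$. In both cases the length in our metric grows by a factor at least $1.9$. So we end with a flat arc over an interval of length $2\delta$ in $(-3\delta,3\delta)$.

The preimages of $1/2$ under $1-2x^2$ are dense, and their orbits avoid $0$. A finite $\delta/2$-dense set of them continues, for $(a,b)$ near $(2,0)$, to arcs of $W^s(p)$ which cross $U$ vertically with slope $O(\beta)$. Our arc crosses one of these transversally.

If a hyperbolic set on a surface contains a nontrivial continuum, then it contains a stable or an unstable arc. Indeed, either a small subcontinuum lies in a local stable manifold, or iterates of smaller and smaller subcontinua accumulate on an unstable arc. Here a stable arc is impossible, since the local unstable manifolds through it would fill an open subset of $\Omega$, which has zero area. The iterates of an unstable arc would cross $W^s(p)$ and so accumulate on $\Gamma$, which meets the hole. The proof for $\epsilon/2$ is the same.
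\end{proof}

\subsection{A thick tree of tips}
Let $\cG$ be the set of points of $U$ within $\beta^{1/2}$ of $(1,0)$ whose forward orbit avoids the hole. There is $\kappa>0$, independent of $b$, with $\|Df^n\|\ge(2\kappa)^n$ on $\cG$ for all $n\ge1$. For $n\le\ell/10$, this follows by comparison with $f(\zeta_\Sigma)$. For larger $n$, \eqref{exp} gives the lower bound $C^{-1}5^{-N}$, and $N=O(\ell)$.

At any point of $U$ where $\|Df^n\|\ge\kappa^n$ for all $n$, the most contracted directions of $Df^n$ converge at rate $(C\beta)^n$. So the recurrence $v_{n+1}=-2ax_nv_n+bv_{n-1}$ along the orbit has a solution with $v_0=1$ and $|v_n|\le(C\beta)^n$. The stable direction is $(e,1)$ with $e=v_1$. For two such points $z,\tilde z$, the Wronskian $W_n=v_n\tilde v_{n-1}-\tilde v_nv_{n-1}$ satisfies $W_{n+1}=-2a(x_n-\tilde x_n)v_n\tilde v_n-bW_n$. Hence
$$|e(z)-e(\tilde z)|\le\sum_{n\ge1}4|x_n-\tilde x_n|\,|v_n\tilde v_n|\,\beta^{-n}\le C\beta|z-\tilde z|\,.$$
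Extend $e$ to the plane, with supremum and Lipschitz constant $O(\beta)$.

The image of the leaf $\theta$ is the curve $x\mapsto(F_\theta(x),x)$, where $F_\theta(x)=1-ax^2+bY_\theta(x)$. The equation $F_\theta'(x)=e(F_\theta(x),x)$ has a unique solution $x_\theta=O(\beta)$. We call $z_\theta=(F_\theta(x_\theta),x_\theta)$ the {\it tip} of the leaf. If $\inf|Y_\theta-Y_{\theta'}|=s$, then $|x_\theta-x_{\theta'}|\le C\beta s$, and the abscissas of the two tips differ by $\asymp\beta s$. So segments joining tips have bounded slope. Moreover, by Lemma~\ref{nonlin}, two tips whose addresses begin with $w$ are at distance at most $\mathsf r(w)$. They are at distance at least $\varrho\,\mathsf r(w)$ if the next blocks of length $M$ differ.

For a tip $z\notin\cG$, let $n(z)$ be the time of its first visit to the hole, and put $\wid(z)=\epsilon/\|Df^{n(z)}(z)\|$. Put $\wid=0$ on $\cG$.

\begin{lemma}\label{gaps}
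If two tips satisfy $|z-z'|\le\rho$ and $\wid(z),\wid(z')\in[\varrho^3\rho,\varrho^2\rho]$, then $|z-z'|<\varrho\rho$.
\end{lemma}

\begin{proof}
Assume $n=n(z)\le n(z')$. We have $|z-z'|\le\epsilon^{-1/3}\wid(z')$, so Lemma~\ref{dist} applies at $z'$ to the segment $[z,z']$. If $n<n(z')$, then $n$ is a step time for $z'$, with $d(f^nz')\le2\epsilon$. By \eqref{exp}, we get $\wid(z')\le C\epsilon^{3/4}\wid(z)$, contrary to the assumption. So $n=n(z')$. The abscissas of $f^n(z)$ and $f^n(z')$ then differ by at most $2\epsilon$, and $|z-z'|\le C\wid(z')<\varrho\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{thick}]
Call a word $w$, of length a multiple of $M$, {\it safe} if $\wid(z_\theta)<\varrho^2\mathsf r(w)$ for all $\theta$ beginning with $w$. The empty word is safe, since $\wid\le C\epsilon$. An unsafe child of a safe word $w$ contains a tip with $\wid\ge\varrho^3\mathsf r(w)$. By Lemma~\ref{gaps}, there is at most one such child. We thus obtain a thick tree of safe words, and $z_\theta\in\cG$ for each of its branches.

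By a theorem of Anosov \cite{An}, each neighbourhood of a totally disconnected hyperbolic set contains a locally maximal hyperbolic set containing it. So there is a locally maximal set $\Lambda$ with $\Omega_\epsilon\subset\Lambda\subset\Omega_{\epsilon/2}$. For each branch, the orbit of $z_\theta$ accumulates only on $\Omega_\epsilon$. Hence $z_\theta$ lies on a stable manifold of one of the finitely many basic sets of $\Lambda$. The points of this manifold near $z_\theta$ satisfy $\|Df^n\|\ge\kappa^n$. So near $z_\theta$ the manifold is tangent to $(e,1)$ and has curvature $O(\beta)$. Since $F_\theta''=-2a+O(\beta)$, the point $\xi(\theta)=f^{-1}(z_\theta)$ is a quadratic tangency.

By Baire's theorem, there are a vertex, an integer $n$ and a basic set $\Lambda_2$ such that $f^n(z_\theta)\in W^s_\loc(\Lambda_2)$ for all branches through this vertex. Quadratic tangencies of one curve with a foliation are isolated, so $\Lambda_2$ is infinite. It is thus a horseshoe, and we have a thick tangency. The transverse intersections are given by Lemmas~\ref{nonlin} and~\ref{hyp}.
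\end{proof}

\section{Proof of smooth rigidity and linear response}\label{final}

Let $f$, $g$ and $h$ be as in Theorem~\ref{rigid}. The closeness of $g$ to $f$, and of $h$ to the identity, is chosen last, after $b$. We write $\Gamma_f=\Gamma$, and $\Gamma_g$ for its continuation. For $F=f$ or $g$, put
$$D^F_j(s)=|(F^j\circ\Gamma_F)'(s)|\,.$$

\subsection{The conjugacy along the invariant manifolds of $p$}\label{along}
The image under $h$ of any given hyperbolic subset of $\Omega$ is hyperbolic, by closeness. We apply this to $\Lambda_1$, $\Lambda_2$ and the closures of two transverse heteroclinic orbits given by Proposition~\ref{thick}. Theorem~\ref{thmlin} and Lemma~\ref{transfer}, together with its time reversal, show that $h$ is linear on $W^u(p)$ and on $W^s(p)\cap U$. In particular, $p$ and $h(p)$ have the same multipliers. We can write
$$h(\Gamma_f(s))=\Gamma_g(\bar h(s))\,,$$
with $\bar h$ smooth and close to the identity.

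By Lemma~\ref{transfer} again, $h$ maps every transverse homoclinic point $z$ of $p$ to a transverse one. Let $P(z)$ be the linear map given by the derivatives of $h$ along $W^u(p)$ and $W^s(p)$ at $z$. Then $P(fz)Df(z)=Dg(hz)P(z)$. The last claim of the lemma, with time reversed, gives $P(f^{-n}z)\to P(p)$. So, for $z=\Gamma_f(s)$,
$$\det P(z)=J(s):=\det P(p)\prod_{n\ge1}\frac{\det Dg(g^{-n}\Gamma_g(\bar h(s)))}{\det Df(f^{-n}\Gamma_f(s))}\,.$$
The right-hand side is a smooth function of all $s$, and it is close to $1$. Put
$$H(s,\eta)=\bigl(\bar h(s),\,\eta J(s)/\bar h'(s)\bigr)\,.$$

\subsection{Temporary stable leaves}
We need coordinates adapted to the contractive curves of \cite{BC,MV}. Let $F=f$ or $g$. Put $s_0(x,y)=x$. Inductively, let $s_j(z)$ be the parameter $s$, close to $s_{j-1}(z)$, of the foot of the perpendicular from $F^j(z)$ to the curve $F^j\circ\Gamma_F$. For this $s$, put
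$$\eta_j(z)=\frac{(F^j\circ\Gamma_F)'(s)\wedge\bigl(F^j(z)-F^j(\Gamma_F(s))\bigr)}{\det DF^j(\Gamma_F(s))}\,,\qquad\Theta^F_j=(s_j,\eta_j)\,.$$

\begin{lemma}\label{leaves}
There is an absolute constant $\epsilon_0>0$ such that the following holds for $\beta^{\epsilon_0}\le\kappa\le\epsilon_0$. Let $z\in U$, with $|x|\le0.85$, satisfy $\|DF^j(z)\|\ge\kappa^j$ for $1\le j\le n$. For $1\le j\le n$, the map $\Theta^F_j$ is defined on a tube containing the level curves of $s_j$ through $B(z,\kappa^{4j})$. These curves are graphs over $|y|\le2$, and on the tubes:
\begin{enumerate}
\item[(a)] $\Theta^F_j$ is $C^1$-close to $(x,y-Y_p(x))$, it has Jacobian $1$ on $\Gamma_F$, and its derivatives of order $i$ are bounded by $C_i\kappa^{-Cij}$, with $C$ absolute;
\item[(b)] $\|\Theta^F_n-\Theta^F_j\|_{C^1}\le\beta^{j/5}$;
\item[(c)] $\|F^j-F^j\circ\Gamma_F\circ s_n\|_{C^1}\le\beta^{j/5}$.
\end{enumerate}
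If $n=\infty$, the level curves through $z$ converge to a stable curve, on which $\Theta^F_j$ converges to a map $\Theta^F_\infty=(s_\infty,\eta_\infty)$. If this curve lies in the stable manifold of the fixed point, then $\eta_\infty$ is an affine function of the linearising coordinate.
\end{lemma}

\begin{proof}
We argue by induction on $j$, working where $|s_j-s_j(z)|<\kappa^{3(j+1)}$. Suppose that $F^j$ is $(\beta\kappa^{-C})^j$-close to $F^j\circ\Gamma_F\circ s_j$. By (a) and interpolation, their derivatives are $(\beta^{1/2}\kappa^{-C})^j$-close. The hypothesis at time $j+1$ then gives $D^F_{j+1}\circ s_j\ge\kappa^{j+1}/3$ on the tube.

The implicit function theorem now yields $s_{j+1}$, with the derivative bounds in (a) and with $|s_{j+1}-s_j|\le(\beta\kappa^{-C})^j$. Interpolation bounds this difference in $C^1$ by $(\beta^{1/2}\kappa^{-C})^j$. For $j=0$, the same holds with $j$ replaced by $1$ in the bounds, because $F-F\circ\Gamma_F\circ s_0=O(\beta)$. So the level curves of $s_{j+1}$ are almost vertical graphs inside the tube. The map $F^{j+1}$ sends each of them into a normal line, with speed $O(|\det DF^{j+1}|/D^F_{j+1})$. This closes the induction.

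The Jacobian of $\Theta^F_j$ at $w$ is
$$\frac{\det DF^j(w)}{\det DF^j(\Gamma_F(s_j(w)))}\cdot\frac1{1-k_jt_j}\,,$$
where $k_j$ is the curvature of $F^j\circ\Gamma_F$ at the foot and $t_j$ is the signed distance from $F^j(w)$ to the foot. Since $\log|\det DF|$ is almost constant in the $C^\infty$ topology, this Jacobian is close to $1$, obeys the derivative bounds in (a), and changes by at most $(\beta\kappa^{-C})^j$ from $j$ to $j+1$. We recover $\eta_j$ by integrating the Jacobian divided by $\partial_xs_j$ along level curves, starting from $\Gamma_F$. One more interpolation bounds $\eta_{j+1}-\eta_j$ in $C^1$ by $(\beta^{1/4}\kappa^{-C})^j$. For small $\epsilon_0$, summing over $j$ gives (a)--(c).

On the stable manifold, $\eta_j$ is asymptotically proportional to the length of the $j$-th image of the arc from $\Gamma_F$ to the point. This gives the last claim.
\end{proof}

\subsection{Anchors and regular points}
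For $T\ge0$, the set $\cA_T$ of {\it anchors} consists of the points $w\in U$ such that, for some $n\le T$,
$$f^n(w)\in W^s_\loc(p)\quad\text{and}\quad\|d(\pi\circ f^n)(w)\|\ge1\,.$$
On $W^s_\loc(p)$, each iterate multiplies $d\pi$ by a factor of modulus at least $1.8$. Hence
\begin{equation}\label{anch}
f^m(\cA_T)\subset\cA_{T+3m}\,,\qquad U\cap f^{-m}(\cA_T)\subset\cA_{T+3m\ell}\,,
\end{equation}
and $\|Df^j\|\ge5^{-T}/2$ on $\cA_T$ for all $j$. Put
$$T_n=\epsilon_0\ell n/10\,,\qquad c=\epsilon_0/(30K')\,,\qquad R=\lceil100/c\rceil\,.$$

Let $V=U\cap\{|x|\le0.8\}$. Every point of $U$ enters $V$ within $N_0$ steps, where $N_0$ depends only on $a_1$. Given $\kappa$, we say that $z$ is {\it $n$-regular} if $z\in V$ and $\|Df^j(z)\|\ge\kappa^j$ for $1\le j\le n$.

\begin{lemma}[Recovery of regularity]\label{restart}
There are $\kappa>0$ and $C_*$, independent of $b$, with the following property. If $z$ is $(t-1)$-regular but not $t$-regular, then $f^m(z)$ is $n$-regular for some $m,n$ with $Rt\le n\le C_*t$ and $1\le m\le n/R$.
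\end{lemma}

\begin{proof}
Put $R_1=10RK'(N_0+1)$ and $C_*=R_1^{8K'+4}$, and let $\kappa$ be small in terms of these. We have $t\ge2$, since $\|Df\|\ge1$. By Lemma~\ref{leaves}(c), $s=s_{t-1}(z)$ satisfies $D^f_t(s)\le2\kappa^t$. By (BC2), there is $s'$ within $\kappa^{2t}$ of $s$ with
\begin{equation}\label{lower}
D^f_j(s')\ge\kappa^{4K't}\qquad\text{for all }j\,.
\end{equation}
Let $w=\Gamma(s')$. Then $D^f_t(s')\le1$ and $|f^tw-f^tz|\le\kappa^t$.

Cut the orbit of $z$, from time $t$ on, into blocks. A block consists of the at most $N_0$ steps needed to enter $V$, followed by $u$ steps, where $u\le\infty$ is minimal such that the entry point is not $u$-regular. Over a block ending before time $C_*t$, the derivative along the orbit of $w$ has norm at most
$$5^{N_0}\kappa^u+C^{C_*t}\kappa^t\le\kappa^{\min(u,t)/2}\,,$$
where $C$ is absolute. By \eqref{lower}, the sum of $\min(u,t)$ over these blocks is at most $8K't$.

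Put $n_i=R_1^it$, and let $0\le i\le8K'$. A block with $u\le n_i$ has length at most $(N_0+1)\min(u,t)\,n_i/t$. So the first block with $u>n_i$ enters $V$ at a time
$$m_i\le t+8K'(N_0+1)n_i+N_0\le n_{i+1}/R\,.$$
If this block had $u\le n_{i+1}$ for each such $i$, we would have $8K'+1$ distinct blocks with $u\ge t$ ending before time $C_*t$, which is impossible. Hence $f^{m_i}(z)$ is $n_{i+1}$-regular for some $i$.
\end{proof}

We fix this $\kappa$. Nothing is known yet about expansion for $g$, so we introduce the following induction hypothesis.

\smallskip
$(\mathrm E_N)$ If $j\le N$, $|s|\le0.85$ and $D^f_j(s)\ge\kappa^j/10$, then $D^g_j(\bar h(s))\ge D^f_j(s)/10$.
\smallskip

If $z$ is $n$-regular and $(\mathrm E_n)$ holds, then Lemma~\ref{leaves} applies to $g$ at $\Gamma_g(\bar h(s_n(z)))$, with $\kappa/200$ in place of $\kappa$. So we can define
$$\Phi_n=(\Theta^g_n)^{-1}\circ H\circ\Theta^f_n\qquad\text{on }B(z,\kappa^{5n})\,.$$
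Its derivatives of order $i$ are bounded by $C_i\kappa^{-Cin}$.

\begin{lemma}\label{base}
On this ball, $|h-\Phi_n|\le\beta^{n/6}$ at all points of $\cA_{2T_n}$. Each point of the ball lies within $\beta^{cn}$ of $\cA_{T_n/2}$.
\end{lemma}

\begin{proof}
Let $w\in\cA_{2T_n}$ lie in the ball. We have $\|Df^j(w)\|\ge\kappa^j/3$ for $j\le n$, and $\|Df^j(w)\|\ge5^{-2T_n}/2\ge\beta^{\epsilon_0j}$ for $j\ge n$. So Lemma~\ref{leaves} applies at $w$ to infinite order, with $\beta^{\epsilon_0}$ in place of $\kappa$. Put $s=s_\infty(w)$.

Let $j$ be any time after $w$ reaches $W^s_\loc(p)$ as in the definition of $\cA_{2T_n}$, and let $\sigma$ be the unstable multiplier of $p$. By Lemma~\ref{leaves}(c), we have $D^f_i(s)\ge C^{-1}|\sigma|^{i-j}$ for large $i$, so that $\Gamma_f(s)$ is a transverse homoclinic point. Lemma~\ref{transfer} gives the same bound for $D^g_i(\bar h(s))$. On the other hand, $D^g_i\le C|\sigma|^{i-j}D^g_j$, since this orbit lies in $W^s_\loc(h(p))$ from time $j$ on. So $D^g_j(\bar h(s))\ge1/C$ for these $j$, and consequently $D^g_j(\bar h(s))\ge5^{-2T_n}/C$ for all $j$.

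Together with $(\mathrm E_n)$, this shows that Lemma~\ref{leaves} applies to $g$ at $\Gamma_g(\bar h(s))$ to infinite order. The conjugacy is linear along the stable curve from $\Gamma_f(s)$ to $w$, so it multiplies $\eta_\infty$ by a constant. Both charts have Jacobian $1$ on the reference curves, so by Subsection~\ref{along} this constant is $J(s)/\bar h'(s)$. Thus $\Theta^g_\infty(h(w))=H(\Theta^f_\infty(w))$, and the first claim follows from Lemma~\ref{leaves}(b).

Now let $w$ be any point of the ball, and put $T=T_n/2-2$. Property (BC2) gives $s'$ within $e^{-T/K'}$ of $s_n(w)$, with $\Gamma(s')\in\cA_T$. As above, Lemma~\ref{leaves} applies to infinite order at $\Gamma(s')$. By (c), the stable curve of this point lies in $\cA_{T+2}$, as far as it lies in $U$. By (a) and (b), it passes within $C(e^{-T/K'}+\beta^{n/5})\le\beta^{cn}$ of $w$.
\end{proof}

\subsection{Models at all points and all scales}
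Put $C_2=2C_*$ and $\tau=c/(100(r+1)^2C_2)$, and take $b$ small in terms of $\tau$. Let $U'=f^2(U)$. Fix a large $n_0\ge RN_0$ such that $B(z,\beta^{\tau n_0/2})\subset U$ for all $z\in U'$.

\begin{definition}
A {\it model of order} $n\ge n_0$ at $z\in U'$ is a smooth map $\Psi$ on $B=B(z,\beta^{\tau n})$ such that:
\begin{enumerate}
\item[(M1)] $\|D^i\Psi\|\le\beta^{-i\tau n}$ for $1\le i\le r+1$;
\item[(M2)] $|h-\Psi|\le\beta^{cn}$ on $\cA_{T_n}\cap B$;
\item[(M3)] each point of $B$ lies within $\beta^{cn/2}$ of $\cA_{T_n}\cap B$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{models}
Assume $(\mathrm E_N)$, and let $n_0\le\bar n\le N/C_*$. Then each $z\in U'$ has a model of some order $n\in[\bar n,C_*\bar n]$.
\end{lemma}

\begin{proof}
Iterate $z$ until it enters $V$. Then apply Lemma~\ref{restart} repeatedly, as long as the current point is not $\bar n$-regular. The successive orders of regularity grow by a factor at least $R$ and are at most $C_*\bar n$. So we obtain $n\in[\bar n,C_*\bar n]$ and $m\le3n/R\le0.03\,cn$ such that $f^m(z)$ is $n$-regular. Let $\Phi_n$ be the map constructed at $f^m(z)$. On $B'=B(z,\rho)$, with $\rho=\beta^{\tau n/2}$, put
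$$\Psi_i=g^{-i}\circ\Phi_n\circ f^m\,,\qquad0\le i\le m\,.$$
Let $Q=\lceil1/\tau\rceil$. On $[-2,2]^2$, both $f^{-1}$ and $g^{-1}$ have $C^Q$ norm at most $C/\beta$. By \eqref{anch} and Lemma~\ref{base}, the set $\cA_{T_n}\cap B'$ is $\beta^{0.9cn}$-dense in $B'$, and $f^m$ maps it into $\cA_{2T_n}$. This gives (M3).

Let $\|\cdot\|_Q$ denote the $C^Q$ norm after rescaling $B'$ to the unit ball. We claim that $\Psi_i$ takes its values in $[-2,2]^2$, that
$$\|\Psi_i\|_Q\le C(C/\beta)^i\,,$$
and that $|\Psi_i-h\circ f^{m-i}|\le(C/\beta)^i\beta^{n/6}$ on $\cA_{T_n}\cap B'$. For $i=0$, this follows from Lemma~\ref{base} and $\rho\ll\kappa^{Cn}$.

Assume the claim for $i$. Moser's inequality \cite{Mo} states that
$$\|G\circ\Psi\|_Q\le C_Q\|G\|_{C^Q([-2,2]^2)}(1+\|\Psi\|_Q)$$
if $\Psi$ takes its values in $[-2,2]^2$. It gives the norm bound for $i+1$. The bound at anchors follows from the Lipschitz bound for $g^{-1}$. Finally, $\Psi_{i+1}$ is close to $h(U)$ at anchors, and it varies by at most $C\rho^{-1}(C/\beta)^m\beta^{0.9cn}\ll1$ between any point and the nearest anchor. So its values lie in $[-2,2]^2$, and the claim is proved.

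The map $\Psi=\Psi_m$ satisfies (M2). Interpolating between its $C^0$ and $C^Q$ norms, we get $\|D^i\Psi\|\le C\rho^{-i}(C/\beta)^{mi/Q}\le\beta^{-i\tau n}$, which is (M1).
\end{proof}

Let $\Psi$ be a model of order $n$ at $z$. Let $\Psi'$ be a model of order $n'\in[n,C_2n]$ at a point $z'\in B(z,\beta^{\tau n}/2)$. Both approximate $h$ on $\cA_{T_n}$. So (M1), (M3) and interpolation give
\begin{equation}\label{compat}
|\Psi-\Psi'|\le\beta^{cn/3}\ \text{ on }B(z',\beta^{\tau n'}/4)\,,\qquad\|D\Psi(z')-D\Psi'(z')\|\le\beta^{cn/8}\,.
\end{equation}

\begin{lemma}\label{allN}
The hypothesis $(\mathrm E_N)$ holds for every $N$.
\end{lemma}

\begin{proof}
It holds for $N=C_*n_0$ if $g$ and $h$ are close enough to $f$ and $\id$. We also assume that $|h-\id|\le\beta^{cC_*n_0}$.

Suppose that $(\mathrm E_N)$ holds, with $N\ge C_*n_0$. At each $z\in U'$, Lemma~\ref{models} gives a chain of models whose orders increase by factors in $[2,C_2]$. The first order is at most $C_*n_0$, and the last order $n$ satisfies $n\ge N/C_2$. The identity is a model of the first order in the chain. By \eqref{compat}, the last model $\Psi$ satisfies
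\begin{equation}\label{nearid}
\|D\Psi(z)-\id\|\le1/100\,.
\end{equation}

Let $j=N+1$ and $D^f_j(s)\ge\kappa^j/10$. We take $z=f^j(\Gamma(s))$. By (BC2), there are $s',s''$ within $4\beta^{cn/2}$ of $s$, at least $\beta^{cn/2}$ apart, with $\Gamma(s'),\Gamma(s'')\in\cA_{T_n/2}$. Since $j\le C_2n+1$ and $b$ is small, \eqref{anch} shows that their images $w',w''$ under $f^j$ lie in $\cA_{T_n}$. These images lie within $\beta^{cn/3}$ of $z$, where $D\Psi$ is within $1/50$ of the identity.

The second derivatives of $f^j\circ\Gamma_f$ and $g^j\circ\Gamma_g\circ\bar h$ are at most $C^j$, and $C^j\beta^{cn/2}\ll\kappa^j$. So $|w'-w''|\ge D^f_j(s)|s'-s''|/2\gg\beta^{cn}$. By (M2),
$$|g^j\Gamma_g(\bar h(s'))-g^j\Gamma_g(\bar h(s''))|=|h(w')-h(w'')|\ge D^f_j(s)|s'-s''|/3\,.$$
The same bound on second derivatives gives $D^g_j(\bar h(s))\ge D^f_j(s)/10$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
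Each $z'\in U'$ now has infinite chains of models. Since $h$ is continuous, (M1)--(M3) show that their values at $z'$ tend to $h(z')$. Summing \eqref{compat} along such a chain, we see that any model $\Psi$ of order $n$ at $z$ satisfies
\begin{equation}\label{approx}
|h-\Psi|\le3\beta^{cn/3}\qquad\text{on }B(z,\beta^{\tau n}/2)\,.
\end{equation}

Let $\rho$ be small. By Lemma~\ref{models}, there is a model at $z$ whose order satisfies
$$\beta^{2(r+1)\tau C_2n}\le\rho\le\beta^{2(r+1)\tau n}\,.$$
By (M1), it differs on $B(z,\rho)$ from its Taylor polynomial of degree $r$ by at most $\beta^{-(r+1)\tau n}\rho^{r+1}\le\rho^{r+1/2}$. By the choice of $\tau$, we also have $\beta^{cn/3}\le\rho^{r+1/2}$. So, at every point of $U'$ and every small scale $\rho$, the map $h$ is within $4\rho^{r+1/2}$ of a polynomial of degree $r$. By Campanato's characterisation of H\"older spaces \cite{Ca}, $h$ is $C^{r+1/2}$ on $U'$.

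By \eqref{approx} and interpolation, $Dh(z)$ is the limit of $D\Psi(z)$ along a chain. It is invertible by \eqref{nearid}. Finally, $h=g^{-2}\circ h\circ f^2$ on $U$, and $h$ is injective.
\end{proof}

\subsection{Dependence on the parameter}

\begin{proof}[Proof of Theorem~\ref{linresp}]
For small $t$, the preceding proof applies to $g=f_t$, with the same anchors and the same constants. In particular $(\mathrm E_N)$ holds for all $N$ and all small $t$. The slopes of $h_t$ on $W^u(p)$ and $W^s(p)$ are determined by the continuation of one transverse homoclinic point, so they are smooth in $t$. Hence $H$ is smooth in $(t,s,\eta)$.

Rescale $t$ so that the $t$-derivatives of $f_t$, $f_t^{-1}$, $\log|\det Df_t|$ and $H$, up to the finite order that we use, are at most $1$ on the relevant compact sets. Then the bounds of Lemma~\ref{leaves}(a) for $f_t$ also hold for mixed derivatives in $(t,z)$, on parameter intervals of length $\kappa^{5n}$. So $\Phi_n$ is a function on a ball of $\real^3$, with the same bounds.

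Lemma~\ref{models} now holds on balls of $\real^3$: we apply Moser's inequality to $(t,z)\mapsto(t,f_t^{-1}(z))$, and the anchors are all pairs $(t,w)$ with $w\in\cA_{T_n}$. The proofs of \eqref{compat} and \eqref{approx} are unchanged. By Campanato's theorem, $(t,z)\mapsto h_t(z)$ is $C^r$.

A $C^r$ conjugacy preserves Lyapunov exponents, unstable manifolds, and absolute continuity along them. So it induces a bijection between SRB measures, and $\int A\,d\mu_t=\int A\circ h_t\,d\mu$. Differentiating under the integral gives the regularity in $t$ and \eqref{formula}. Differentiating $h_t\circ f=f_t\circ h_t$ at $t=0$ gives \eqref{tce}.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{nonlin} on the nonlinear horseshoe}\label{appA}

Let $p_a$ be the positive fixed point of $1-ax^2$. Put $g_0(x)=\sqrt{(1-x)/a}$ and $g_\pm=\pm g_0\circ g_0$. For $a$ near $2$, the maps $g_\pm$ contract a complex neighbourhood of $[-1/2,1/2]$ into itself, with disjoint images. For small $b$, they give a two-leg horseshoe of $f^2$ which contains $p$. For $\theta\in\{\pm\}^{\mathbb N}$, put
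$$N_\theta(x,a)=\lim_{n\to\infty}\partial_x\log|(g_{\theta_n}\circ\dots\circ g_{\theta_1})'(x)|\,.$$
These functions extend holomorphically to a fixed neighbourhood of $[-1/2,1/2]\times\{2\}$, and they depend continuously on $\theta$ in the supremum norm.

They do not all coincide. Indeed, for $\theta=+{+}{+}\cdots$ and $\theta'=-{+}{+}\cdots$, we have
$$N_\theta(p_a)-N_{\theta'}(p_a)=g_+'(p_a)\bigl(N_\theta(p_a)+N_\theta(-p_a)\bigr)\,,\qquad N_\theta(x)=\sum_{n\ge0}\frac{(g_0^n)'(x)}{2(1-g_0^n(x))}\,.$$
The sum $N_\theta(p_a)+N_\theta(-p_a)$ is real analytic for $a>1.9$, and it tends to $1$ as $a\to\infty$.

Let $m$ be the largest integer such that $(2-a)^m$ divides all the differences $N_\theta-N_{\theta'}$. The quotients depend continuously on $(\theta,\theta')$. One of them does not vanish identically at $a=2$, so it is nonzero at some point $x_*$ of the Cantor set of $g_\pm$. Hence there are $j$ and $c>0$ such that
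\begin{equation}\label{uni}
|N_{\bar\theta}(x,a)-N_{\bar\theta'}(x,a)|\ge c(2-a)^m
\end{equation}
for all $a<2$ close to $2$, all $x$ in a neighbourhood of the convex hull of the $j$-cylinder of $x_*$, and all $\bar\theta,\bar\theta'$ which agree with $\theta,\theta'$ in the first $j$ places.

Form two words of length $2j$. Both begin with the itinerary of length $j$ of $x_*$, and they end with the reversals of $\theta_1\dots\theta_j$ and $\theta'_1\dots\theta'_j$. They define a two-leg horseshoe $\Lambda_1$ for $f^{k_0}$, with $k_0=4j$. Using the metric of Section~\ref{henon}, we may take $\sigma_1=1.9^{k_0}$, $\sigma_2=2.1^{k_0}$, $\lambda_1=\beta^{k_0}/\sigma_2$ and $\lambda_2=\beta^{k_0}/\sigma_1$. This gives \eqref{pinch}.

Since the Jacobian is constant, $-\Delta$ may be computed with the logarithm of the unstable derivative, in the coordinate $x$. Let $x,x'$ be the abscissas of $\omega$ and $[\omega,\omega']$. The terms with $n\ge0$ add up to the increment, from $x$ to $x'$, of the logarithm of the derivative of the stable holonomy between the two unstable leaves. The stable slope solves $e=b/(2ax+e\circ f)$, so the section theorem gives it an extension of $C^2$ norm $O(\beta)$. Hence this holonomy tends to the identity in $C^2$ as $b\to0$.

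The backward orbits along the two leaves converge, with their derivatives, to the one-dimensional ones. Therefore
$$|\Delta(\omega,\omega')|=\Big|\int_x^{x'}\bigl(N_{\bar\theta}-N_{\bar\theta'}+o(1)\bigr)\Big|\,,$$
uniformly as $b\to0$, where $\bar\theta,\bar\theta'$ are the two pasts. If $\omega_n\ne\omega'_n$, then $|x-x'|\ge C^{-1}\sigma_2^{-n}$. So \eqref{uni} and $a\le a_1<2$ give \eqref{NL}.

Finally, consider two backward orbits with the same $x_0$, on the leaves $\theta$ and $\theta'$. Their differences $\delta_i=x_i-x'_i$ satisfy
$$\frac{\delta_{-i}}{\delta_{-i-1}}=\frac b{a(x_{-i}+x'_{-i})+\delta_{-i+1}/\delta_{-i}}\,.$$
So $Y_\theta(x_0)-Y_{\theta'}(x_0)=\delta_{-1}$ is comparable to the product of $\beta/|2ax_{-i}|$ over the common part of the itineraries, uniformly for complex $x_0$ near $[-1/2,1/2]$. Let $\mathsf r(w)$ be this product over $k_0|w|$ steps, on the leaf $w000\dots$ and for $x_0=0$. The stated bounds follow, with Cauchy's estimate for the $C^1$ norm.\qed

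\section{Proof of Lemma~\ref{bound} on bound periods}\label{appB}

Here constants depend only on $\chi$, $K$ and $k$, and $o(1)$ is small when $\delta$ is small and then $b$ is small. By \eqref{choosek}, replacing $J$ by $Z_\Sigma$ changes the $2$-jets of the first $N$ images by $O(\epsilon^{10})$. This is negligible in all the estimates below, so we assume $J=Z_\Sigma$.

Let $c_n$ be the abscissa of $f^n(\zeta_\Sigma)$. The choice of $\gamma_0$ gives $|c_n|\ge2\beta^{1/50}$ for $1\le n\le N$. Define $e_{N+1}=0$ and
$$m_n=-(2ac_n+e_{n+1})\,,\qquad e_n=-b/m_n\,,\qquad P_n=m_1\cdots m_{n-1}\,.$$
Then $|e_n|\le\beta^{9/10}$ and $|c_n|\le|m_n|\le5$. Any tangent vector along the orbit satisfies
$$v_n-e_nv_{n-1}=P_n(v_1-e_1v_0)\,.$$
So the first inequality of (BC1) gives $|P_n|\ge C^{-1}e^{\chi n}$. Let $F(x)$ be the abscissa of the image of the point of $Z_\Sigma$ above $x$. The third inequality of (BC1) gives $|F'(c_0)-e_1|\le C/|P_N|\le\epsilon^3$. In particular $c_0=O(\beta^{9/10})$.

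Let $c_0+t_0$ be the abscissa of $z$, so that $d=d(z)=|t_0|$. Let $\nu$ be the least integer with $|P_\nu|\ge d^{-7/4}$. Then $2k+2<\nu\le(2/\chi)\log(1/d)\le N$, and $|c_n|\ge d^{1/40}$ for $1\le n\le\nu$.

For complex $t$ with $|t-t_0|\le d/2$, let $c_n+\delta_n(t)$ be the abscissa of the $n$-th image of the point of $Z_\Sigma$ above $c_0+t$. Put $u_n=\delta_n-e_n\delta_{n-1}$. Then
$$u_1=-at^2(1+o(1))\,,\qquad u_{n+1}=m_nu_n-a\delta_n^2\,.$$
We claim that, for $1\le n\le\nu$,
\begin{equation}\label{ind}
u_n=-at^2P_n(1+o(1))\,,\qquad|\delta_n-u_n|\le\beta^{1/2}|t^2P_n|+\beta^{n/2}|t|\,.
\end{equation}
The second bound follows inductively from $\delta_n-u_n=e_n\delta_{n-1}$ and $|P_{n-1}|\le\beta^{-1/50}|P_n|$. For the first, note that
$$\Big|\frac{u_{n+1}}{t^2P_{n+1}}-\frac{u_n}{t^2P_n}\Big|\le C\frac{d^2|P_n|}{|m_n|}+C\beta^n\le Cd^{1/5}+C\beta^n\,,$$
and that the sum of these terms over $1\le n<\nu$ is $o(1)$.

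By \eqref{ind}, $|\delta_n|\le Cd^{1/4}\le|c_n|/2$, which proves the first assertion of the lemma. For $\nu-2k-1\le n\le\nu$, we have $|P_n|\ge5^{-2k-1}d^{-7/4}$, and so $\delta_n=-at^2P_n(1+o(1))$. On $|t-t_0|\le d/4$, Cauchy's estimates give
$$\delta_n'=-2atP_n(1+o(1))\,,\qquad|\delta_n''|\le C|P_n|\,.$$
For $n=\nu$, these imply the required bounds on $\psi$.

They also show that $f^n(J')$ is a graph with $|Y'|\le\beta^{-1/40}$ and $|Y''|\le1/\epsilon$ for $\nu-2k\le n\le\nu$. Each further iterate replaces a bound $B$ on $|Y''|$ by $(4+\beta B)\beta^{-3/50}$. Since $k\ge2L$, the arcs $f^n(J')$ are flat for $\nu-k\le n\le\nu$. Thus $f^\nu(J')$ is settled.\qed

\end{document}
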